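\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{teo}{Theorem}
\newtheorem{co}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newcommand{\Rn}{{\mathbb R}^n}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Hu}{{\cal H}^1}
\newcommand{\NN}{{\cal N}}
\newcommand{\PP}{{\cal P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\gc}{\gamma_{\cal C}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\title{{\bf A traveling salesman formula for analytic capacity and for the Riesz capacity of homogeneity $-1$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We describe analytic capacity, continuous analytic capacity and the capacity of the signed Riesz kernel $x/|x|^2$ in $\Rn$, up to constants, in terms of lengths of curves and coverings by balls only. We also find the optimal dependence on the distortion in the bilipschitz invariance of analytic capacity.
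\end{abstract}

\section{Introduction}

For $0<\alpha<n$ and a compact set $E\subset\Rn$, let $\gamma_\alpha(E)$ be the supremum of $|\langle T,1\rangle|$ over the real distributions $T$ on $E$ such that every component of $(x/|x|^{1+\alpha})*T$ is bounded by $1$. For $E\subset\C$, the analytic capacity $\gamma(E)$ is the supremum of $|f'(\infty)|$ over the functions analytic off $E$ with $|f|\le1$. If $f$ is also required to be continuous on $\C$, one gets the continuous analytic capacity $\gc(E)$.

Tolsa \cite{T1} showed that $\gamma$ is comparable to its analogue for positive measures, and is therefore semiadditive. Prat \cite{P} extended this to every $\gamma_\alpha$. Recently Sarkar \cite{S} has announced that $\gamma$ is subadditive.

Behind these results lies Painlev\'e's problem, which asks for a metric description of the capacities and of their null sets. For $0<\alpha<1$ and $n-1<\alpha<n$, the capacity $\gamma_\alpha$ is comparable to a capacity of non-linear potential theory \cite{MPV,JNRT}. For $\alpha=1$ and $\alpha=n-1$, the known descriptions are suprema over measures whose Menger curvature, or whose $\beta$-numbers, are under control \cite{T1,AT,DT}. These conditions measure closeness to lines or hyperplanes. Their stability under bilipschitz maps is far from evident, and for $\gamma$ it is the main theorem of \cite{T3}.

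In this paper we solve the case $\alpha=1$ in the terms used by Painlev\'e and Denjoy, that is, with coverings and rectifiable curves. No measures and no straight lines appear in the answer.

By a {\em curve} we mean a compact connected set of positive and finite length. A {\em network} $\NN=\{(\Gamma_j,\theta_j)\}$ is a non-empty countable family of curves $\Gamma_j\subset\Rn$ with weights $\theta_j>0$, whose {\em cost}
$$W(\NN)=\sum_j\theta_j^3\,\Hu(\Gamma_j)$$
is finite. A network defines a gauge on closed balls and a Hausdorff content:
$$h_\NN(B)=\sup_j\,\theta_j\diam(\Gamma_j\cap 2B),\qquad
H_\NN(E)=\inf\Big\{\sum_i h_\NN(B_i):E\subset\bigcup_iB_i\Big\}.$$

\begin{teo}\label{main}
For every compact set $E\subset\Rn$, $n\ge2$,
\begin{equation}\label{formula}
\gamma_1(E)\approx\sup_\NN\frac{H_\NN(E)^{3/2}}{W(\NN)^{1/2}},
\end{equation}
with constants depending only on $n$. For $n=2$ the same holds for $\gamma(E)$. Moreover,
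\begin{equation}\label{formulac}
\gc(E)\approx\sup_{\NN,\,F}\frac{H_\NN(F)^{3/2}}{W(\NN)^{1/2}},
\end{equation}
where $F$ runs over the compact subsets of $E$ that meet no curve of $\NN$.
\end{teo}

So {\em a compact plane set is removable for bounded analytic functions if and only if it has zero content for every network}. A network with a single curve gives Denjoy's conjecture, in the quantitative form due to Murai \cite{M}. For the $N$-th generation $K_N$ of the four corner Cantor set, take one diagonal of weight $1$ in each square of generation at most $N$. The cost is about $N$ and the content is about $1$, in agreement with the estimate $\gamma(K_N)\approx N^{-1/2}$ of \cite{MTV}.

Call a map $\phi:E\to\R^m$, $m\ge2$, an {\em $L$-expansion} if
$$|x-y|\le|\phi(x)-\phi(y)|\le L|x-y|,\qquad x,y\in E.$$
Every bilipschitz map is a multiple of an expansion. The cost of a network is linear in length, and this leads to the sharp form of Tolsa's bilipschitz theorem.

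\begin{teo}\label{bilip}
If $E\subset\Rn$ is compact and $\phi:E\to\R^m$ is an $L$-expansion, then
\begin{equation}\label{dist}
C^{-1}L^{-1/2}\,\gamma_1(E)\le\gamma_1(\phi(E))\le CL^{3/2}\,\gamma_1(E),
\end{equation}
where $C=C(n,m)$. For $n=m=2$ the same holds for $\gamma$ and $\gc$. For $\gamma$ and $\gamma_1$ both powers of $L$ are optimal.
\end{teo}

Notice that $\phi$ only has to be defined on $E$.

Both theorems come from a traveling salesman theorem for measures. We say that $\mu$ has {\em linear growth} if $\mu(B(x,r))\le r$ for all $x$ and $r$. Let $c(x,y,z)$ be the inverse of the radius of the circle through $x,y,z$, and let
$$c^2(\mu)=\iiint c(x,y,z)^2\,d\mu(x)\,d\mu(y)\,d\mu(z).$$
A network {\em carries} $\mu$ if $\mu(B)\le h_\NN(B)$ for every closed ball. Write $W(\mu)$ for the infimum of the costs of such networks.

\begin{teo}\label{tst}
Let $\mu$ be a compactly supported measure in $\Rn$ with linear growth. Then
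$$\|\mu\|+c^2(\mu)\approx\|\mu\|+W(\mu).$$
If $\phi$ is an $L$-expansion of $\supp\mu$, then
\begin{equation}\label{curvL}
c^2(\phi_\#\mu)\le CL\,\big(\|\mu\|+c^2(\mu)\big).
\end{equation}
\end{teo}

Let $\|{\cal C}_\mu\|$ be the norm of the Cauchy transform on $L^2(\mu)$.

\begin{co}\label{oper}
If $\mu$ is a compactly supported plane measure without atoms and $\phi:\supp\mu\to\C$ is an $L$-expansion, then $\|{\cal C}_{\phi_\#\mu}\|\le C\sqrt L\,\|{\cal C}_\mu\|$.
\end{co}

For Lebesgue measure on an interval this contains Murai's bound for the Cauchy integral on Lipschitz graphs \cite{M}, which David \cite{D} showed to be sharp.

The closest earlier work is \cite{T3}. There a measure of finite curvature is approximated by a hierarchy of Ahlfors regular curves through a corona decomposition, and (\ref{curvL}) is proved for bilipschitz maps of the plane, with an unspecified constant. The idea of such a hierarchy is Tolsa's; it builds on L\'eger's work \cite{L} and was developed further in \cite{AT}. Curves were drawn from $L^2$ flatness of general measures in \cite{BS}. As far as we know, formulas (\ref{formula}) and (\ref{formulac}) and the sharp exponents are new. So is the short construction of Section 3, which treats each density level separately. It needs no doubling cubes, no stopping at high density and no Lipschitz graphs.

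Our results are confined to $\alpha=1$. In particular we do not settle the conjecture, recalled in \cite{P}, that $\gamma_\alpha$ is comparable to a non-linear Riesz capacity for all non-integer $\alpha$.

In Section 2 we list the results that we quote and deduce Theorem \ref{bilip} and Corollary \ref{oper} from Theorem \ref{tst}. In Section 3 we build a network from a measure of finite curvature. In Section 4 we estimate the measures carried by a network, together with their images. Theorems \ref{tst} and \ref{main} are proved in Section 5.

Balls are closed and dyadic cubes are half open. A cube $Q$ has center $x_Q$, diameter $r(Q)$ and dyadic parent $\widehat Q$. We put $\Theta_\mu(x,r)=\mu(B(x,r))/r$ and $M\mu(x)=\sup_r\Theta_\mu(x,r)$. Constants depend only on the dimensions unless we say otherwise.

\section{Proof of Theorem \ref{bilip} and Corollary \ref{oper}}

\subsection{Known results}

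{\bf (A)} (Jones \cite{J}, Okikiolu \cite{O}.) For a bounded set $F\subset\Rn$ and a dyadic cube $P$, let
$$\beta_F(P)=\inf_\Lambda\sup_{y\in F\cap3P}\frac{\dist(y,\Lambda)}{r(P)},$$
where $\Lambda$ runs over lines, and $\beta_F(P)=0$ if $F\cap3P$ is empty. The least length of a compact connected set containing $F$ is comparable to $\diam F+\sum_P\beta_F(P)^2r(P)$.

\medskip\noindent
{\bf (B)} For compact $E\subset\Rn$,
$$\gamma_1(E)\approx\sup\{\|\mu\|:\ \supp\mu\subset E,\ \mu\mbox{ has linear growth},\ c^2(\mu)\le\|\mu\|\}.$$
In the plane this is \cite{T1}, and it holds for $\gamma$ too. In $\Rn$ it is \cite[Theorem 1]{P} combined with the identity of Melnikov and Verdera \cite{MV}, which is valid in all dimensions, as in \cite[Chapter 4]{T4}. By \cite{T2}, $\gc(E)$ is comparable to the same supremum restricted to measures of {\em zero density}, meaning that $\Theta_\mu(x,r)\to0$ as $r\to0$ for $\mu$-almost every $x$.

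If $\mu$ has linear growth and $c^2(\mu)\le a^2\|\mu\|$ with $a\ge1$, then $\mu/a$ is admissible in (B).

\medskip\noindent
{\bf (C)} Set
$$\beta_\mu(x,r)^2=\inf_\Lambda\frac1r\int_{B(x,r)}\frac{\dist(y,\Lambda)^2}{r^2}\,d\mu(y),\qquad
J(\mu)=\iint_0^\infty\beta_\mu(x,r)^2\,\Theta_\mu(x,r)\,\frac{dr}r\,d\mu(x).$$
If $\mu$ is compactly supported and has linear growth, then $c^2(\mu)\le C(\|\mu\|+J(\mu))$. In the plane this is the easier half of a theorem of Azzam and Tolsa \cite{AT}. In $\Rn$ it follows from the $L^2$ estimate of Girela-Sarri\'on \cite{G} and the Melnikov--Verdera identity.

\medskip\noindent
{\bf (D)} (See \cite[Chapter 3]{T4}.) Let $\mu$ be a plane measure without atoms. If $\|{\cal C}_\mu\|\le1$, then $\mu/C$ has linear growth and $c^2(\mu|_A)\le C\mu(A)$ for all Borel sets $A$. Conversely, if $\mu$ has linear growth and $c^2(\mu|_Q)\le\mu(Q)$ for all squares $Q$, then $\|{\cal C}_\mu\|\le C$.

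\subsection{The distortion estimates}

Let $\mu$ be admissible for $E$ in (B), and let $\nu=\phi_\#\mu$. Since $\phi$ does not decrease distances,
\begin{equation}\label{dens}
\Theta_\nu(\phi(x),r)\le\Theta_\mu(x,r),\qquad x\in\supp\mu .
\end{equation}
Hence $\nu/2$ has linear growth, and it has zero density if $\mu$ does. By (\ref{curvL}), $c^2(\nu)\le CL\|\nu\|$. So $\nu/(C\sqrt L)$ is admissible for $\phi(E)$, which gives the first inequality in (\ref{dist}) for the three capacities. The second is the first one applied to the $L$-expansion $L\phi^{-1}$, because the capacities are homogeneous of degree one.

For Corollary \ref{oper}, normalize so that $\|{\cal C}_\mu\|=1$. Given a square $Q$, apply (\ref{curvL}) to a fixed multiple of $\mu|_{\phi^{-1}(Q)}$. By (D) we get $c^2(\nu|_Q)\le CL\,\nu(Q)$. The converse part of (D), applied to $\nu/(C\sqrt L)$, gives the result.

\subsection{Optimality}

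Let $K_N\subset[0,1]^2$ be the $N$-th generation of the four corner Cantor set, and let $\pi(x,y)=(x+2y)/\sqrt5$. The $4^k$ squares of generation $k$ project onto the $4^k$ equal intervals that tile $I=[0,3/\sqrt5]$. For each $1\le k\le N$, remove from $I$ the points at distance less than $4^{-k}|I|/(8N)$ from an endpoint of an interval of generation $k$. The remaining compact set $E$ has length at least $3|I|/4$, so $\gamma(E)=|E|/4\ge c$.

For $x\in E$, let $\phi(x)$ be the point of $\pi^{-1}(x)$ on the rising diagonal of the square of generation $N$ that lies over $x$. Then $|\phi(x)-\phi(y)|\ge|x-y|$, because $\pi\circ\phi$ is the identity. On each interval of generation $N$ the map $\phi$ is $2$-Lipschitz. If $x$ and $y$ are first separated at generation $k\le N$, then
$$|x-y|\ge\frac{4^{-k}|I|}{4N},\qquad|\phi(x)-\phi(y)|\le\sqrt2\,4^{1-k}.$$
Thus $\phi$ is an $L$-expansion with $L=17N$. By \cite{MTV},
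$$\gamma(\phi(E))\le\gamma(K_N)\le CN^{-1/2}\le CL^{-1/2}\gamma(E).$$
The map $L\phi^{-1}$ shows that the other exponent is optimal too. \qed

\section{Construction of a network}

\begin{prop}\label{build}
A non-zero compactly supported measure $\mu$ with linear growth and finite curvature is carried by a network of cost at most $C(\|\mu\|+c^2(\mu))$.
\end{prop}

Let $\ep<1$ be a small power of $2$, to be chosen in terms of $n$ alone. In this section $C_\ep$ may depend on $\ep$, while $C$, $C_0$ and $C_1$ do not.

\subsection{Flatness and spread}

For a dyadic cube $Q$, put $B_Q=B(x_Q,11r(Q))$ and $B^*_Q=B(x_Q,20r(Q))$. Define
$$b(Q)=\min_\Lambda\int_{B_Q^*}\frac{\dist(y,\Lambda)^2}{r(Q)^2}\,d\mu(y),\qquad
t(Q)=\inf_{z\in\Rn}\frac{\mu\big(B_Q\setminus B(z,\ep r(Q))\big)}{r(Q)} .$$
Fix a minimizing line $\Lambda_Q$ that meets $B^*_Q$.

\begin{lemma}\label{curv}
$\sum_Qt(Q)^2\,b(Q)\le C_\ep\,c^2(\mu)$.
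\end{lemma}

\begin{proof}
Write $r=r(Q)$. Take $x,y\in B_Q$ with $|x-y|>\ep r$. The distance from $z\in B_Q^*$ to the line through $x$ and $y$ is $c(x,y,z)|z-x||z-y|/2$. Therefore
$$b(Q)\le Cr^2\int c(x,y,z)^2\,d\mu(z).$$
The set of these pairs $(x,y)$ has $\mu\times\mu$ measure at least $t(Q)^2r^2$. Integrate over it and sum in $Q$. A given pair occurs for at most $C_\ep$ cubes.
\end{proof}

Now fix a level $\theta>0$. A cube $Q$ is {\em dense} if $\mu(Q)\ge\theta r(Q)$. It is {\em rich} if $t(Q)\ge\ep\theta$, and {\em poor} otherwise.

\begin{lemma}\label{lines}
Let $Q$ be rich, and let $\Lambda,\Lambda'$ be lines with
$$\int_{B_Q}\big(\dist(y,\Lambda)^2+\dist(y,\Lambda')^2\big)\,d\mu(y)\le\delta^2\,\theta r(Q).$$
Then $\dist(p,\Lambda')\le\dist(p,\Lambda)+C_\ep\delta$ for every $p\in B_Q$.
\end{lemma}

\begin{proof}
Write $r=r(Q)$ and $\delta'=\delta\sqrt{2/\ep}$. Outside a set of measure at most $\ep\theta r/2$, the points of $B_Q$ are within $\delta'$ of both lines. Since $Q$ is rich, two of these points satisfy $|y_1-y_2|>\ep r$.

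If $\delta'\ge\ep r/4$, then $\dist(p,\Lambda')\le|p-y_1|+\delta'\le C_\ep\delta$. Otherwise the projections of $y_1$ and $y_2$ on $\Lambda$ are at least $\ep r/2$ apart, and each is within $2\delta'$ of $\Lambda'$. The projection of $p$ on $\Lambda$ is an affine combination of them with coefficients bounded by $C/\ep$. So it is within $C_\ep\delta$ of $\Lambda'$.
\end{proof}

\subsection{One curve}

Fix a dyadic cube $R$. We sort its subcubes, one generation at a time.

If $R$ is poor, we {\em mark} it, {\em release} it, set $p_R=x_R$ and stop. If $R$ is rich, we {\em keep} it. Once the kept cubes of some generation are known, we treat their children as follows.
\begin{enumerate}
\item A child $Q$ with $\dist(x_Q,\Lambda_{\widehat Q})>r(Q)$ is called {\em far} and is set aside. For any other child, $p_Q$ denotes the projection of $x_Q$ on $\Lambda_{\widehat Q}$. Thus $|p_Q-x_Q|\le r(Q)$.
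\item We run through the other children in any order. On reaching a poor cube $Q$ that has not been released, we {\em mark} it. We then {\em release} all the children $Q'$ that are neither far nor already released and satisfy $|x_{Q'}-x_Q|\le10r(Q)$. These include $Q$, and they all lie in $B_Q$.
\item The children that are neither far nor released are {\em kept}. They are rich.
\end{enumerate}
Every subcube of $R$ is either kept or contained in a far or released cube. Put
$$\PP(R)=\frac1\theta\sum_{Q\ {\rm kept}}b(Q),$$
which is finite by Lemma \ref{curv}. The points of a far cube $Q$ are at distance at least $r(\widehat Q)/4$ from $\Lambda_{\widehat Q}$, and so
\begin{equation}\label{far}
\sum_{Q\ {\rm far}}\mu(Q)\le16\,\theta\,\PP(R).
\end{equation}

\begin{lemma}\label{onecurve}
There is a curve $\Gamma_R$ with $\diam\Gamma_R\ge r(R)$ such that
\begin{enumerate}
\item[\rm(i)] $\Hu(\Gamma_R)\le C_0\,r(R)+C_\ep\PP(R)$,
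\item[\rm(ii)] $\dist(x_Q,\Gamma_R)\le10r(Q)$ for every dense kept cube $Q$,
\item[\rm(iii)] $\sum_{Q\ {\rm marked}}r(Q)\le\Hu(\Gamma_R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $R$ is poor, take a segment of length $r(R)$. Assume then that $R$ is rich.

{\em The points to be joined.} Let $F_0$ consist of the points $p_Q$ with $Q$ marked, together with the limit points of the infinite decreasing chains of kept cubes. Call a dense kept cube $Q\ne R$ {\em stray} if $\dist(x_Q,F_0)>10r(Q)$.

A stray cube $Q$ has finitely many kept subcubes, for otherwise its closure would contain a limit point. It has no released subcube either, since the marked point responsible for the release would be within $6r(Q)$ of $x_Q$. So $Q$ is a union of far cubes, and it contains a minimal stray cube. The family ${\cal S}$ of minimal stray cubes is disjoint. By (\ref{far}),
\begin{equation}\label{stray}
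\sum_{Q\in{\cal S}}r(Q)\le\frac1\theta\sum_{Q\in{\cal S}}\mu(Q)\le16\,\PP(R).
\end{equation}
Let $F=F_0\cup\{p_Q:Q\in{\cal S}\}$. Every dense kept cube $Q\neq R$ has a point of $F$ within $10r(Q)$ of its center.

To each $p\in F$ we attach a chain of kept cubes $R=Q_0\supset Q_1\supset\cdots$. For a limit point it is an infinite chain that defines $p$, and we say that $p$ has size $0$. For $p=p_Q$ the chain ends at $\widehat Q$, and $p$ has size $r(Q)$. In both cases
\begin{equation}\label{near}
|p-x_{Q_i}|\le r(Q_i)\quad\mbox{for all }i.
\end{equation}
In particular $\diam F\le2r(R)$.

If $Q$ is marked and $p$ is any other of these points, of size at most $r(Q)$, then
\begin{equation}\label{sep}
|p-p_Q|\ge8r(Q).
\end{equation}
Indeed, $p$ is within $r(Q)$ of the center of a cube $Q'\ne Q$ of the same generation as $Q$ that is kept or marked. By step 2, $|x_{Q'}-x_Q|>10r(Q)$.

{\em The Jones sum of $F$.} We claim that
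\begin{equation}\label{jones}
\sum_P\beta_F(P)^2r(P)\le C\,r(R)+C_\ep\PP(R).
\end{equation}
The cubes with $r(P)>r(R)$ contribute at most $Cr(R)$, because $\diam F\le2r(R)$. The cubes $P$ such that $3P$ contains a point $p_Q$ with $Q\in{\cal S}$ and $r(Q)\ge r(P)$ contribute at most $C\PP(R)$, by (\ref{stray}).

Let $P$ be any other cube with $\beta_F(P)\ne0$, so that $F\cap3P$ has at least two points. Applying (\ref{sep}) to a point of largest size, we see that all the points of $F\cap3P$ have size less than $r(P)$. Hence the chain of each $p\in F\cap3P$ contains a cube $Q^p$ with $r(Q^p)=r(P)$. Fix one of these cubes and call it $Q^*$. By (\ref{near}), $|x_{Q^p}-x_{Q^*}|\le5r(P)$, and so $B_{Q^p}\subset B^*_{Q^*}$.

Put $\delta(Q)=(r(Q)b(Q)/\theta)^{1/2}$. Lemma \ref{lines} gives
$$\dist(p,\Lambda_{Q^*})\le\dist(p,\Lambda_{Q^p})+C_\ep\big(\delta(Q^*)+\delta(Q^p)\big).$$
For consecutive cubes in the chain of $p$ it gives
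$$\dist(p,\Lambda_{Q_i})\le\dist(p,\Lambda_{Q_{i+1}})+C_\ep\big(\delta(Q_i)+\delta(Q_{i+1})\big).$$
Now $\dist(p,\Lambda_{Q_i})$ vanishes at the end of a finite chain, and tends to $0$ along an infinite one. Therefore
$$\dist(p,\Lambda_{Q^*})\le C_\ep\,\delta(Q^*)+C_\ep\sum_{Q_i\subset Q^p}\delta(Q_i).$$
The diameters of the $Q_i$ decrease geometrically, so the Cauchy--Schwarz inequality yields
$$\beta_F(P)^2r(P)\le\frac{C_\ep}\theta\sum_Q\Big(\frac{r(Q)}{r(P)}\Big)^{1/2}b(Q).$$
The sum is over the kept cubes $Q\subset B(x_P,3r(P))$ with $r(Q)\le r(P)$. A given $Q$ occurs for boundedly many $P$ in each generation. Summing in $P$ proves (\ref{jones}).

{\em Conclusion.} Use (A) to join the points of $F$. Add a segment of length $10r(R)$ that passes through $x_R$ and, if $F\ne\emptyset$, through a point of $F$. The resulting curve $\Gamma_R$ satisfies (i) and (ii). By (\ref{sep}), the balls $B(p_Q,r(Q))$ with $Q$ marked are disjoint. The curve passes through the center of each of them and leaves it. This gives (iii).
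\end{proof}

\subsection{Iteration}

We now deal with the dense subcubes of $R$ that were not kept. We shall cover most of them by a family of {\em successors} of $R$.

Inside a far cube, the successors are its maximal dense subcubes, possibly the far cube itself. By (\ref{far}), their diameters add up to at most $16\PP(R)$.

Next let $Q$ be marked. As $Q$ is poor, there is a ball $D$ of radius $\ep r(Q)$ with $\mu(B_Q\setminus D)<\ep\theta r(Q)$. Among the subcubes of the cubes released by $Q$, consider
\begin{itemize}
\item the cubes of diameter $\ep r(Q)$ that meet $D$, and
\item the dense cubes disjoint from $D$.
\end{itemize}
The maximal cubes of this collection are also declared successors. There are at most $C$ of the first kind. Those of the second kind are disjoint subsets of $B_Q\setminus D$. So the diameters of these successors add up to at most $C_1\ep\,r(Q)$.

A dense subcube of a cube released by $Q$ that lies in no successor must meet $D$ and have diameter between $\ep r(Q)$ and $r(Q)$. We call it {\em exceptional}. There are boundedly many in each generation, so their diameters add up to at most $Cr(Q)$.

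Choose $\ep$ so that $C_0C_1\ep\le1/2$. From now on the constants may depend on this $\ep$. By Lemma \ref{onecurve},
\begin{equation}\label{contract}
\sum_{R'\ {\rm successor}}r(R')\le C_1\ep\,\Hu(\Gamma_R)+16\PP(R)\le\frac12\,r(R)+C\PP(R).
\end{equation}
The successors are disjoint proper subcubes of $R$, and none of them contains a cube kept for $R$. Every dense subcube of $R$ is kept, or exceptional, or contained in a successor.

\begin{proof}[Proof of Proposition \ref{build}]
Start with the maximal dense cubes at level $\theta$. Their diameters add up to at most $\|\mu\|/\theta$. Apply the construction to each of them, then to their successors, and so on. Call all these cubes {\em roots}.

No cube is kept for two different roots. Hence
$$\sum_{R\ {\rm root}}\PP(R)\le\PP_\theta:=\frac1\theta\sum_{Q:\,t(Q)\ge\ep\theta}b(Q).$$
Summing (\ref{contract}) over the first $k$ generations of roots and letting $k\to\infty$, we find
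$$\sum_{R\ {\rm root}}r(R)\le\frac{2\|\mu\|}\theta+C\PP_\theta .$$

Let ${\cal G}_\theta$ consist of the curves $\Gamma_R$, together with a segment of length $r(P)$ through the center of each exceptional cube $P$. The total length of ${\cal G}_\theta$ is at most $C(\|\mu\|/\theta+\PP_\theta)$. The roots shrink at each step, so every dense cube $Q$ is kept or exceptional for some root. Thus some $\Gamma\in{\cal G}_\theta$ satisfies
\begin{equation}\label{serve}
\dist(x_Q,\Gamma)\le10r(Q),\qquad\diam\Gamma\ge r(Q).
\end{equation}

Let $\theta$ run over the powers of $2$. By linear growth there are no dense cubes when $\theta>1$. Give the curves of ${\cal G}_\theta$ the weight $C_2\theta$. By Lemma \ref{curv}, the cost of the resulting network $\NN$ is at most
$$C\sum_{\theta\le1}\theta^2\|\mu\|+C\sum_Qb(Q)\sum_{\theta\le t(Q)/\ep}\theta^2\le C\big(\|\mu\|+c^2(\mu)\big).$$

It remains to see that $\NN$ carries $\mu$. Let $B=B(x,r)$ have positive measure. Some dyadic cube $Q$ that meets $B$ satisfies $r/50<r(Q)\le r/25$ and $\mu(Q)\ge\mu(B)/C$. Take the power of $2$ with $\theta\le\mu(Q)/r(Q)<2\theta$, and a curve $\Gamma\in{\cal G}_\theta$ as in (\ref{serve}). Since $\Gamma$ is connected, $\diam(\Gamma\cap2B)\ge r(Q)/2$. So $\mu(B)\le C\theta\diam(\Gamma\cap2B)$, and it suffices to take $C_2$ large.
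\end{proof}

\section{Measures carried by a network}

The gauge $h_\NN$ increases with the ball. Since $\diam(\Gamma_j\cap2B)$ is at most both $\Hu(\Gamma_j)$ and $4r$ when $B$ has radius $r$, we also have
\begin{equation}\label{gauge}
h_\NN(B(x,r))\le W(\NN)^{1/3}(4r)^{2/3}.
\end{equation}

\begin{prop}\label{flat}
Let $A\ge1$, and let $\mu$ be a finite compactly supported measure with $\mu(B)\le h_\NN(AB)$ for all balls $B$. Then, with constants that may depend on $A$:
\begin{enumerate}
\item[\rm(a)] $\int(M\mu)^2\,d\mu\le C\,W(\NN)$.
\item[\rm(b)] $J(\phi_\#\mu)\le CL\,W(\NN)$ for every $L$-expansion $\phi$ of $\supp\mu$.
\item[\rm(c)] If every curve of $\NN$ is $\mu$-null, then $\mu$ has zero density.
\end{enumerate}
\end{prop}

\begin{proof}
{\em Step 1: long curves.} For each $j$ and each $k\ge1$, add to the network a segment of length $2^k\diam\Gamma_j$ and weight $2^{-k}\theta_j$ that starts at a point of $\Gamma_j$. By (\ref{gauge}) the measure $\mu$ has no atoms, so we may choose these segments to be $\mu$-null. Then multiply all the weights by $8A$. The cost changes by a bounded factor, and we keep the same notation for the new network.

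Put $a=3A$. For every $x\in\supp\mu$ and $\rho>0$ there is now an index $j$ with
\begin{equation}\label{long}
\dist(x,\Gamma_j)\le a\rho,\qquad\diam\Gamma_j\ge\rho,\qquad\Theta_\mu(x,\rho)\le\theta_j .
\end{equation}
To see this, take an original curve $\Gamma$, with original weight $\theta$, such that
$$\mu(B(x,\rho))\le2\theta\diam\big(\Gamma\cap B(x,2A\rho)\big).$$
If $\diam\Gamma\ge\rho$, use $\Gamma$. Otherwise use the segment attached to $\Gamma$ whose length is in $[\rho,2\rho)$.

\medskip\noindent
{\em Step 2: the mass served by one curve.} Put $D=5(a+1)$. Call $B(x,\rho)$ a {\em $j$-ball} if
$$\dist(x,\Gamma_j)\le a\rho,\qquad\diam\Gamma_j\ge\rho,\qquad\Theta_\mu(x,D\rho)\le2\theta_j .$$
For a $j$-ball, the larger ball $B(x,(a+1)\rho)$ contains a part of $\Gamma_j$ of length at least $\rho/2$. Apply the $5r$-covering lemma to these larger balls. We get a Borel set $U_j$ that contains all the $j$-balls and satisfies
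\begin{equation}\label{U}
\mu(U_j)\le4D\,\theta_j\,\Hu(\Gamma_j).
\end{equation}

Given $x\in\supp\mu$ and $r>0$, let $k\ge0$ be the least integer with $\Theta_\mu(x,D^{k+1}r)\le2\Theta_\mu(x,D^kr)$. It exists because $\mu$ is finite. Choose $j$ as in (\ref{long}) for $\rho=D^kr$. Then $B(x,\rho)$ is a $j$-ball, and $\Theta_\mu(x,\rho)\ge2^k\Theta_\mu(x,r)$. We have thus assigned to $(x,r)$ a pair $(j,k)$ such that
\begin{equation}\label{assign}
B(x,r)\subset U_j,\qquad\Theta_\mu(x,r)\le2^{-k}\theta_j,\qquad\dist(x,\Gamma_j)\le aD^kr .
\end{equation}

It follows that $(M\mu)^2\le\sum_j\theta_j^2\,\chi_{U_j}$ on $\supp\mu$. Together with (\ref{U}), this proves (a).

For (c), note that $\mu$-almost every $x$ lies on no curve and satisfies $\sum_j\theta_j^2\chi_{U_j}(x)<\infty$. Fix such an $x$ and $\eta>0$. Only finitely many indices $j$ have $x\in U_j$ and $\theta_j>\eta$, and their curves are at positive distance from $x$. If one of them is assigned to $(x,r)$ with $r$ small, then $k$ is large by (\ref{assign}). Hence $\limsup_{r\to0}\Theta_\mu(x,r)\le\eta$.

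\medskip\noindent
{\em Step 3: flatness of the image.} By Kirszbraun's theorem, $\phi$ extends to an $L$-Lipschitz map of $\Rn$. The set $\Gamma'_j=\phi(\Gamma_j)$ is connected, and its length is at most $L\Hu(\Gamma_j)$. Let $\nu=\phi_\#\mu$.

For each dyadic cube $Q\subset\R^m$ with $\nu(Q)>0$, choose $z_Q\in\supp\mu$ with $\phi(z_Q)\in Q$. Put $s_Q=2r(Q)$ and $V_Q=B(\phi(z_Q),s_Q)$. Discretizing the definition of $J$, we obtain
\begin{equation}\label{disc}
J(\nu)\le C\sum_Q\Big(\frac{\nu(V_Q)}{s_Q}\Big)^2e(Q),\qquad
e(Q)=\inf_\Lambda\int_{V_Q}\frac{\dist(y,\Lambda)^2}{s_Q^2}\,d\nu(y).
\end{equation}
Let $(j,k)$ be the pair assigned to $(z_Q,s_Q)$. Since $\phi$ does not decrease distances on $\supp\mu$, the set $V'_Q=\supp\mu\cap\phi^{-1}(V_Q)$ lies in $B(z_Q,s_Q)$. In particular $V'_Q\subset U_j$ and $\nu(V_Q)\le2^{-k}\theta_js_Q$.

Let $P_Q$ be the ancestor of $Q$ with side length in $[2s_Q,4s_Q)$, so that $2V_Q\subset3P_Q$. Write $d_j(x)=\dist(x,\Gamma_j)$. We claim that
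\begin{equation}\label{eQ}
e(Q)\le C\,\nu(V_Q)\,\beta_{\Gamma_j'}(P_Q)^2+C\int_{V'_Q}\min\Big(1,\frac{L\,d_j(x)}{s_Q}\Big)^2d\mu(x).
\end{equation}
Take a line $\Lambda$ that meets the closure of $3P_Q$ and is optimal for $\beta_{\Gamma'_j}(P_Q)$. Let $x\in V'_Q$. If $Ld_j(x)\le s_Q$, then $\phi(x)$ is within $Ld_j(x)$ of a point of $\Gamma'_j\cap2V_Q$, and that point is within $\beta_{\Gamma'_j}(P_Q)r(P_Q)$ of $\Lambda$. Otherwise we only use $\dist(\phi(x),\Lambda)\le Cs_Q$. This proves (\ref{eQ}).

Insert (\ref{eQ}) in (\ref{disc}). By (A), the first terms add up to at most
$$C\sum_j\theta_j^3\sum_P\beta_{\Gamma'_j}(P)^2r(P)\le CL\,W(\NN).$$

For the second terms, fix $j$, $k$ and $x\in U_j$. Consider the cubes $Q$ with assigned pair $(j,k)$ and $x\in V'_Q$. There are boundedly many in each generation, and they satisfy $d_j(x)\le(a+1)D^ks_Q$ by (\ref{assign}). Hence
$$\sum_Q\min\Big(1,\frac{L\,d_j(x)}{s_Q}\Big)^2\le C(1+k+\log L).$$
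By (\ref{U}), the second terms add up to at most
$$C\sum_{j,k}4^{-k}(1+k+\log L)\,\theta_j^2\,\mu(U_j)\le C(1+\log L)\,W(\NN).$$
This proves (b).
\end{proof}

\section{Proof of Theorems \ref{tst} and \ref{main}}

\begin{proof}[Proof of Theorem \ref{tst}]
Proposition \ref{build} gives $W(\mu)\le C(\|\mu\|+c^2(\mu))$. Let $\phi$ be an $L$-expansion of $\supp\mu$. By (\ref{dens}), the measure $\phi_\#\mu/2$ has linear growth. So (C) and Proposition \ref{flat}(b) give
$$c^2(\phi_\#\mu)\le C\big(\|\mu\|+L\,W(\mu)\big).$$
Taking $\phi$ to be the identity, we get the first assertion. The two inequalities together give (\ref{curvL}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\em The upper bound for the capacities.} Let $\mu\ne0$ be admissible in (B). By Proposition \ref{build}, it is carried by a network $\NN$ with $W(\NN)\le C\|\mu\|$. Then $H_\NN(F)\ge\mu(F)$ for every compact set $F$. Therefore
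$$\frac{H_\NN(E)^{3/2}}{W(\NN)^{1/2}}\ge c\,\|\mu\| .$$
If $\mu$ has zero density, it vanishes on all sets of finite length. So some compact $F\subset E$ with $\mu(F)\ge\|\mu\|/2$ meets no curve of $\NN$. By (B), the left sides of (\ref{formula}) and (\ref{formulac}) are at most a constant times the right sides.

\medskip\noindent
{\em The lower bound.} Fix a network $\NN$ and a compact set $F\subset E$ with $H_\NN(F)>0$. Write $W=W(\NN)$. We run Frostman's construction with the gauge $h_\NN$, which is finite by (\ref{gauge}).

Let $B^Q$ be the ball circumscribed to the dyadic cube $Q$, and fix a dyadic length $\ell_0\ge\diam F$. For a small dyadic length $\ell$, put a mass $h_\NN(B^Q)$ at a point of $F\cap Q$, for each cube $Q$ of side $\ell$ that meets $F$. Go up through the generations until side $\ell_0$. Whenever the mass of a cube $Q$ exceeds $h_\NN(B^Q)$, scale it down to that value.

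The resulting measure $\mu_\ell$ satisfies $\mu_\ell(Q)\le h_\NN(B^Q)$ for all cubes of side between $\ell$ and $\ell_0$. Moreover, $F$ is covered by disjoint cubes for which equality holds, so $\|\mu_\ell\|\ge H_\NN(F)$. Take a weak limit as $\ell\to0$ and divide it by a dimensional constant. Since $h_\NN$ is monotone, we obtain a measure $\mu$ on $F$ and a constant $A=A(n)$ such that
$$\|\mu\|\ge c\,H_\NN(F),\qquad\mu(B)\le h_\NN(AB)\quad\mbox{for all balls }B .$$

Let $\lambda^2=C_3W/\|\mu\|$, with $C_3$ large. By Proposition \ref{flat}(a) and Chebyshev's inequality, there is a compact set $G\subset F$ with $\mu(G)\ge\|\mu\|/3$ on which $M\mu\le\lambda$. The measure $\sigma=\mu|_G/(2\lambda)$ has linear growth. The functional $J$ is monotone and homogeneous of degree $3$, so Proposition \ref{flat}(b) gives
$$J(\sigma)\le\frac{CW}{\lambda^3}\le C\|\sigma\| .$$
By (C), $c^2(\sigma)\le C\|\sigma\|$. Hence (B) yields
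$$\gamma_1(E)\ge c\,\|\sigma\|\ge c\,\frac{\|\mu\|}\lambda\ge c\,\frac{H_\NN(F)^{3/2}}{W^{1/2}},$$
and the same bound for $\gamma(E)$ in the plane. The choice $F=E$ completes the proof of (\ref{formula}).

If $F$ meets no curve of $\NN$, then $\sigma$ has zero density by Proposition \ref{flat}(c). The same bound then holds for $\gc(E)$, which proves (\ref{formulac}).
\end{proof}

\end{document}
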